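\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\varepsilon}
\newcommand{\Gc}{\mathring G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\bD}{\mathbf D}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\av}[1]{\langle #1\rangle}
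\newcommand{\lap}{\lessapprox}

\title[The optimal window of bulk universality]{The optimal window of bulk universality for random band matrices in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H$ be a complex Hermitian Gaussian band matrix on $(\mathbb Z/L\mathbb Z)^d$, $d\ge6$, with band width $W\ge L^\delta$, and let $\eta_c=(W/L)^{d/2}$. We prove that its eigenvalues in a bulk window of size $\omega\le L^{-\e}\eta_c$ agree in total variation with those of a deterministically rescaled GUE matrix, up to an error $O((\omega/\eta_c)^{1/20})$. For $\omega\ge L^{\e}\eta_c$ the two laws are asymptotically singular. Thus the GUE describes about $(WL)^{d/2}$ consecutive eigenvalues, and stops doing so below the Thouless energy $(W/L)^2$. The main step is an estimate for quartic eigenvector overlaps with precision $(WL)^{-d/2}$.
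\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $H=(h_{xy})$ be a random Hermitian matrix indexed by the torus $\mathbb Z_L^d$, which has $N=L^d$ sites. It is a random band matrix of band width $W$ if its entries are centered and independent up to symmetry, with variances $s_{xy}$ concentrated on $|x-y|\lesssim W$. We normalize $\sum_ys_{xy}=1$, so that the spectrum follows the semicircle law on $[-2,2]$. These matrices are a standard model for the Anderson transition. For $d\ge3$, their bulk eigenvalues are expected to have GOE/GUE statistics once $W$ exceeds a large constant.

Xu, Yang, Yau and Yin \cite{XYYY} proved that the bulk correlation functions converge weakly to those of the GUE when $d\ge7$ and $W\ge L^{95/(d+95)+\e}$. Since then the condition on $W$ has been relaxed considerably. Universality for $W\ge L^{1/2+\e}$ in $d=1$ is due to Yau and Yin \cite{YY}, and to Erd\H os and Riabov \cite{ER} for general models. For block variance profiles and $W\ge L^\delta$, it was proved for $d=2$ in \cite{DYYY2} and for $d\ge3$ in \cite{DYYY3}, the work closest to ours. Delocalization at polylogarithmic band width in $d=2$ is obtained in \cite{LY}, and recent results on the Anderson model appear in \cite{OAI,YaYi}. These universality theorems concern a fixed number of eigenvalues and a fixed test function.

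Here we ask how many eigenvalues the GUE describes at once. The customary answer is those in a window shorter than the Thouless energy $(W/L)^2$. In high dimensions there is an earlier obstruction. The Altshuler--Shklovskii formulas \cite{AS}, studied rigorously in \cite{EK} for windows of size $\omega\gg W^{-d/3}$, suggest for $d\ge5$ a contribution $N\omega^2W^{-d}$ to the number variance. It is of order one when $\omega$ equals
\[
\eta_c:=(W/L)^{d/2}.
\]
We show that $\eta_c$ is the true limit of universality. For $d\ge6$ and $W\ge L^\delta$ we prove the following.
\begin{itemize}
\item[(i)] Below $\eta_c$, the joint law of all eigenvalues in a window at a fixed energy is close to the GUE law in total variation. On the microscopic scale the error is $O(N^{-1/40})$, however small $\delta$ is.
\item[(ii)] Above $\eta_c$, the total variation distance tends to one.
\item[(iii)] The eigenvector overlaps that govern the eigenvalues are, up to an error $(WL)^{-d/2}$, those of a unitarily invariant ensemble.
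\end{itemize}
The proof uses neither Dyson Brownian motion nor a Green's function comparison. Its external inputs are classical, and the local law it needs is proved below.

\subsection{Main results}

\begin{assumption}\label{ass}
Fix $d\ge6$ and $\delta>0$, and let $L^\delta\le W\le L$. The matrix $H$ is Hermitian, centered and Gaussian, with $\E h_{xy}h_{x'y'}=s_{xy}\delta_{xy'}\delta_{yx'}$. Here $s_{xy}=s(x-y)$, where $s$ is even, $\sum_xs(x)=1$, and for some $c>0$ and every $k$,
\begin{equation}\label{profile}
cW^{-d}\mathbf 1_{|x|\le cW}\le s(x)\le C_kW^{-d}(1+|x|/W)^{-k}.
\end{equation}
\end{assumption}

This assumption is in force throughout. It covers the model of \cite{XYYY}, whose profile is a rescaled Schwartz function that is positive at the origin.

An event holds with high probability if its complement has probability $O(N^{-D})$ for every $D$. We write $X\prec Y$ if $|X|\le N^\e Y$ with high probability for every $\e>0$. Fix $\kappa>0$ and an energy $|E|\le2-\kappa$. Let $V$ be an $N\times N$ GUE matrix with $\E|V_{xy}|^2=1/N$. For two random matrices, let $d_\omega(\cdot,\cdot)$ be the total variation distance between the laws of their eigenvalue configurations in $[E-\omega,E+\omega]$.

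\begin{thm}[Bulk universality in total variation]\label{thm:main}
There are deterministic numbers $\fa,\fb$ with $|\fa-1|+|\fb|\prec W^{-d}$ such that, for any fixed $\e>0$,
\[
d_\omega(H,\fa V+\fb)\le C(\omega/\eta_c)^{1/20}\qquad\text{for all }N^{-1}\le\omega\le N^{-\e}\eta_c .
\]
\end{thm}

\begin{thm}[Optimality of the window]\label{thm:opt}
Fix $\e>0$. If $N^\e\eta_c\le\omega\le\kappa/2$, then
\[
\inf_{a>0,\,b\in\mathbb R}d_\omega(H,aV+b)\to1.
\]
\end{thm}

The numbers $\fa,\fb$ are given in \eqref{ab}. They account for the deviation of the density of states from the semicircle. Theorem \ref{thm:main} applies to every statistic of up to $N^{-\e}(WL)^{d/2}$ consecutive eigenvalues, for instance their smallest and largest gaps. It also contains the universality theorem of \cite{XYYY}. Let $\rho^{(k)}_H$ be the $k$-th marginal of the density of the unordered eigenvalues.

\begin{corollary}
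For fixed $k$ and compact $B\subset\mathbb R^k$, we have $\int_B|\rho_H^{(k)}-\rho_V^{(k)}|(E+\mathbf x/N)\,\dd\mathbf x\to0$.
\end{corollary}
\begin{proof}
For $\omega=C/N$ the bound in Theorem \ref{thm:main} is $O(N^{-1/40})$. Both matrices have $O_\prec(1)$ eigenvalues in this window, by Theorem \ref{thm:LL} below and \cite{EYY}. This proves the claim with $\fa V+\fb$ in place of $V$. The correlation functions of these two matrices converge locally uniformly to the same sine determinant.
\end{proof}

We use the abbreviations
\[
r=W^{-d},\quad \sigma=\frac1{N\eta_c}=r\eta_c,\quad \Psi_\eta^2=r+\frac1{N\eta},\quad \vartheta_\eta=r+\frac1{N\eta^2},\quad \sigma_\eta=\Big(\frac{\vartheta_\eta}N\Big)^{1/2}\asymp\sigma+\frac1{N\eta}.
\]
Let $\lambda_i$ and $u_i$ be the eigenvalues and normalized eigenvectors of $H$, and put
\[
a_{ij}=N\sum_{x,y}s_{xy}\bar u_i(x)u_j(x)\bar u_j(y)u_i(y),\qquad c_{ij}=N\sum_{x,y}s_{xy}|u_i(x)|^2|u_j(y)|^2 .
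\]

\begin{thm}[Eigenvector overlaps]\label{thm:ov}
For every $\e>0$ there are real random variables $\alpha,\beta$, defined on an enlarged probability space, such that the following holds with high probability. We have $|\alpha-1|+|\beta|\le N^\e r$ and $|\alpha-\E\alpha|\le N^\e\sigma^{1/2}$. Whenever $\lambda_i$ and $\lambda_j$ are within $N^{-\e}\eta_c$ of $E$,
\begin{gather}
|a_{ij}-\alpha\delta_{ij}-\beta|+|c_{ij}-\alpha-\beta\delta_{ij}|\le N^\e\sigma,\label{ov1}\\
\Big|\sum_{l:\,N|\lambda_i-\lambda_l|>1}\frac{2(c_{il}-\alpha)}{N(\lambda_i-\lambda_l)}-\lambda_i+\alpha\frac{\lambda_i-\fb}{\fa^2}\Big|\le N^\e\sigma.\label{ov2}
\end{gather}
\end{thm}

Let $G(z)=(H-z)^{-1}$, let $m(z)$ be the Stieltjes transform of the semicircle law, and put $\Gc=G-m$. We write $\av X=N^{-1}\Tr X$, $S=(s_{xy})$, and
\[
\cS^+[X]=\diag\Big(\sum_ys_{xy}X_{yy}\Big)_x,\qquad \cS^-[X]=S\circ X,
\]
where $\circ$ is the entrywise product. Let $\bD=\{z:|\re z|\le2-\kappa,\ 0<\im z\le1/\kappa\}$.

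\begin{thm}[Local law]\label{thm:LL}
There is a deterministic function $m_W$, analytic near $\overline{\bD}$, with $|m_W-m|+|m_W'-m'|\prec r$, such that for $z\in\bD$ with $\eta=\im z\ge N^{-1+\e}$,
\begin{gather}
\|\Gc\|_{\max}\prec\Psi_\eta,\qquad \max_y\sum_{x\ne y}\big(|G_{xy}|^4+|G_{yx}|^4\big)\prec\vartheta_\eta,\label{LL1}\\
\|\partial_z\Gc\|_{\max}+\|G\cS^+[\Gc]G\|_{\max}\prec(\vartheta_\eta/\eta)^{1/2},\qquad \av G-m_W\prec\sigma_\eta.\label{LL2}
\end{gather}
\end{thm}

For block profiles, \eqref{LL1} follows from \cite{DYYY3}. We set
\begin{equation}\label{ab}
\fa=|m_W(E)|^{-1},\qquad \fb=E+2\fa^2\re m_W(E),
\end{equation}
so that $\fa^{-1}m((z-\fb)/\fa)$ and $m_W(z)$ agree at $z=E$.

The exponent $1/20$ is not optimal, and windows within a factor $N^\e$ of $\eta_c$ are not treated. We expect the same threshold for $d=4,5$, but \eqref{lowmodes} requires $d\ge6$. Real and non-Gaussian entries are not considered.

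\subsection{Some key ideas}

In the variables $x_i=N(\lambda_i-E)$, Gaussian integration by parts in $\E\Tr(H\sum_if_iu_iu_i^*)$ and first order perturbation theory give, for functions $f_i$ of the eigenvalues,
\begin{equation}\label{stein}
\E\Big[\sum_{i,j}a_{ij}\partial_jf_i+\sum_if_i\Big(\sum_{j\ne i}\frac{2c_{ij}}{x_i-x_j}-\lambda_i\Big)\Big]=0 .
\end{equation}
For the GUE, $a_{ij}=\delta_{ij}$ and $c_{ij}=1$. We insert into \eqref{stein} the optimal transport map from the law of $n$ consecutive eigenvalues to a log-gas. This bounds their relative entropy by the sum of the squared errors in \eqref{ov1}, that is, by $n^2\sigma^2$, which explains the threshold. The argument adapts the transport proof of the logarithmic Sobolev inequality \cite{CE}, with $(a_{ij})$ in the role of a Stein kernel \cite{LNP,Fa}. Comparison with a local log-gas goes back to \cite{BEY}. Another route from integration by parts to universality is developed in \cite{BH}.

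For small $W$, the precision $\sigma$ is smaller than a large power of $W^{-d}$, so $\alpha-1$ and $\beta$ cannot be treated as errors. The overlaps are matrix elements of an operator on $\mathbb C^N\otimes\mathbb C^N$. In a window of size $\eta_c$, the root mean square of all its matrix elements is of order $\sigma$. We show that, once its partial traces are subtracted, this mean square does not grow when the window is shrunk to a few eigenvalues along a Brownian flow. The flow is that of \cite{SW,DY,YY}, and measuring overlaps by traces of resolvents is as in \cite{CES,XYYY}.

The local law combines the local expansions of \cite{YYY,XYYY} with Meyer's inequality. As in \cite{LY,OAI,YaYi}, we follow the matrix $(|G_{xy}|^2)$ and no longer resolvent loops. The use of the fourth moments in \eqref{LL1} comes from \cite{BDH,OAI}.

Section \ref{sec:tools} contains the tools for the local law. The main results are proved in Section \ref{sec:main}, apart from Proposition \ref{prop:gibbs} and Lemma \ref{lem:ope}, which are proved in Sections \ref{sec:gibbs} and \ref{sec:ope}.

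\section{Local expansions and the resolvent flow}\label{sec:tools}

\subsection{Preliminaries}

Since $\kappa$ is arbitrary, we enlarge $\bD$ slightly when needed. All our quantities have moments bounded by powers of $N$, so estimates with $\prec$ pass to expectations. By a union bound over a net, they hold simultaneously for all times and spectral parameters. Vectors are identified with diagonal matrices. We use Ward's identity $\sum_y|G_{xy}|^2=\sum_y|G_{yx}|^2=\im G_{xx}/\im z$ without comment.

The eigenvectors of $S$ are $\psi_q(x)=e^{\ii q\cdot x}$, with eigenvalues $\hat s(q)$. By \eqref{profile},
\[
\fd(q):=1-\hat s(q)\asymp\min(1,W^2|q|^2),\qquad \hat s(q)\ge-1+c .
\]
Let $\Pi_\mu$ project onto the modes with $\fd(q)<\mu$. For $\mu\le c$ there are at most $CNr\mu^{d/2}$ such modes $q\ne0$, and there are none if $\mu\le c(W/L)^2$. For $z\in\bD$ and $0\le t\le1$,
\begin{equation}\label{stab}
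\|(1-tm^2S)^{-1}\|_{\infty\to\infty}\le C\log N,\qquad |(1-tm^2S)^{-1}_{xy}|\le Cr\log N\quad(x\ne y).
\end{equation}
Indeed, as in \cite{EKYY}, expand in powers of $(1+tm^2S)/2$, whose norm is at most $1$ on $\ell^\infty$ and at most $1-c$ on $\ell^2$. The second bound follows from the first and $s_{xy}\le Cr$.

Let $\partial_{xy}=\partial/\partial h_{xy}$, with $h_{xy}$ and $h_{yx}$ treated as independent variables, and let $|\nabla F|^2=\sum s_{xy}|\partial_{xy}F|^2$. We use three standard inequalities, in which $\Lambda\ge N^{-C}$ is deterministic.
\begin{itemize}
\item[(G1)] If $F(H)$ is a scalar or a matrix, and $\sum s_{xy}(\partial_{xy}F)^*\partial_{xy}F$ and $\sum s_{xy}\partial_{xy}F(\partial_{xy}F)^*$ have norm $\prec\Lambda^2$, then $\|F-\E F\|\prec\Lambda$ \cite{Pi,LP}.
\item[(G2)] Let $\mathsf D(y)=\sum_{x,a}(h_{xa}y_{xa}-s_{xa}\partial_{ax}y_{xa})$. Then $\E\mathsf D(y)=0$. If $\sum s_{xa}(|y_{xa}|^2+|\nabla y_{xa}|^2)\prec\Lambda^2$, then $\mathsf D(y)\prec\Lambda$. This is Meyer's inequality \cite[Section 1.5]{Nu}.
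\item[(G3)] A continuous matrix martingale starting at zero, whose row and column quadratic variations have norm $\prec\Lambda^2$, has norm $\prec\Lambda$ \cite{BGM}.
\end{itemize}

Let $H_t$ be the matrix Brownian motion with $H_0=0$ and $H_1=H$. For $z\in\bD$ put $z_t=z+(1-t)m(z)$, $G^z_t=(H_t-z_t)^{-1}$ and $\Gc_t^z=G_t^z-m(z)$. Labels in the lower half-plane are defined by conjugation. Then $\im z_t\asymp\im z+1-t$, $z_t+tm=-1/m$, $\Gc_0^z=0$, and
\begin{equation}\label{flow}
\dd G=-G\,\dd H\,G+G\cS^+[\Gc]G\,\dd t .
\end{equation}

\subsection{Local expansions}

In this subsection $G=G_t^z$, $\eta=\im z_t\ge1/N$ and $P=(|G_{xy}|^2)$. We assume $\|\Gc\|_{\max}\prec N^{-c}$. A \emph{monomial} is a product $X=\prod_{e=1}^k\Gc_{x_ey_e}$ of bounded degree $k$. Let $X^{(v)}$ be obtained by adding $v$ to all indices, and let $\mathbf X=\sum_vX^{(v)}$.

\begin{lemma}\label{lem:exp}
For every monomial $X$ of positive degree and every $D>0$,
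\[
\mathbf X=Nc_X+\mathsf D(y)+\mathcal R,\qquad y_{xa}=\sum_\nu c_\nu G_{a,x+v_\nu}X_\nu^{(x)} .
\]
Here the $X_\nu$ are monomials, the coefficients are deterministic, $\sum_\nu|c_\nu|\prec1$, and $|\mathcal R|+|\partial_{uv}\mathcal R|\prec N^{-D}$. The constant $c_X$ is analytic in $z$ and is $O_\prec(r)$ on the $(\log N)^{-2}$-neighborhood of $\bD$.
\end{lemma}

\begin{proof}
We take $t=1$; in general $S$ is replaced by $tS$, also in $\mathsf D$. Decrease $c$ so that $\Psi=N^{-c}$ satisfies $\Psi^3\ge r$. The \emph{size} of a monomial of degree $k$ with coefficient $c'$ is $|c'|\Psi^k$. Write $X=\Gc_{xy}X'$ and $\mathsf D_x=\sum_a[h_{xa}G_{ay}X'-s_{xa}\partial_{ax}(G_{ay}X')]$. Using $HG=1+zG$ we get
\begin{equation}\label{expand}
X=-m\mathsf D_x+m\sum_as_{xa}\Gc_{aa}G_{xy}X'+m\sum_as_{xa}G_{ay}\sum_{e\ge2}G_{x_ea}G_{xy_e}\prod_{e'\ne1,e}\Gc_{x_{e'}y_{e'}} .
\end{equation}
Call an expression \emph{reduced} if it is a combination, with total coefficient $\prec1$, of terms of type $\mathsf D_x$ and of monomials of total size $\prec\Psi^{k+1}$. We show that $X$ is reduced, by downward induction on the number of its distinct indices.

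Substitute $G=m+\Gc$ in the two sums. Terms of degree $k+1$ are reduced. So are terms containing $\delta_{ay}$ or $\delta_{x_ea}$, which have coefficient $O(r)$ and degree at least $k-2$. Every other term is $m^2\sum_as_{xa}$ times the monomial obtained from $X$ by moving the first row index, and one column index equal to $x$, to $a$. Values of $a$ that already occur in $X$ have total coefficient $O(r)$. For the other values the number of distinct indices increases, unless $x$ occurs in $X$ exactly twice, once as a row and once as a column index.

In that case, let $X(b)$ be $X$ with $x$ replaced by $b$. By \eqref{expand}, $X(b)-m^2\sum_as_{ba}X(a)$ is reduced unless $b$ is one of the other indices. Multiply by $(1-m^2S)^{-1}_{xb}$ and sum over $b$. By \eqref{stab} the exceptional $b$ have coefficient $\prec r$. So $X$ is reduced.

Repeat this for all resulting nonconstant monomials until their total size is below $N^{-D-C}$, and sum over translations. Every constant term carries a factor $r$. The procedure does not depend on $z$, and \eqref{stab} persists on the stated neighborhood by a Neumann series.
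\end{proof}

\begin{lemma}\label{lem:conc}
Suppose that the sum of fourth powers in \eqref{LL1} is $\prec\vartheta$, where $\vartheta\ge r$ is deterministic. Then $\|PSP\|_{\max}\prec\vartheta$ and $\mathbf X-Nc_X\prec(N\vartheta)^{1/2}$. If also $\|(1-\Pi_\mu)P\|+\|P(1-\Pi_\mu)\|\prec\Lambda$, then
\begin{equation}\label{derconc}
|\partial_{uv}\mathbf X-\E\partial_{uv}\mathbf X|^2\prec\vartheta(1+\vartheta+\Lambda)+(\Pi_\mu)_{00}\,\eta^{-3}.
\end{equation}
\end{lemma}

\begin{proof}
Call a vector $f$ \emph{flat} if $\|f\|_1\prec1/\eta$ and $\|f\|_2^2\prec\vartheta$. Each row and column of $P$ is a flat vector plus a bounded multiple of a coordinate vector, and $S$ maps it to a flat vector. Hence the entries of $SP$, $PS$ and $PSP$ are $\prec\vartheta$. Since $|\nabla G_{xy}|^2=(PSP)_{xy}$, we have $\sum_as_{xa}|y_{xa}|^2\prec\vartheta$ and $|\nabla y_{xa}|^2\prec\vartheta$. Now (G2) bounds $\mathbf X-Nc_X$.

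Next, $\partial_{uv}\mathsf D(y)=y_{uv}+\mathsf D(\partial_{uv}y)$, and $y_{uv}-\E y_{uv}\prec\vartheta^{1/2}$ by (G1). We apply (G2) to the second term. In $\partial_{uv}y_{xa}$, one factor $G_{pq}$ is replaced by $-G_{pu}G_{vq}$, where $q$ is a translate of $x$ and $p$ is either $a$ or a translate of $x$. If $p=a$, summing the square against $s_{xa}$ gives $(SP)_{xu}$. Otherwise the factor $G_{a,x+v_\nu}$ contributes $\vartheta$. Thus $\sum_{x,a}s_{xa}|\partial_{uv}y_{xa}|^2\prec\vartheta(1+\vartheta)$.

The same bound holds for the terms of $\sum s_{xa}|\nabla\partial_{uv}y_{xa}|^2$ in which $\nabla$ acts on another factor. If it acts on $G_{pu}$ or $G_{vq}$, we obtain an entry of $PSP$ plus a term $f^\top Pf'$ with $f,f'$ flat. Inserting $1=(1-\Pi_\mu)+\Pi_\mu$ bounds this term by $\Lambda\vartheta+(\Pi_\mu)_{00}\eta^{-3}$.
\end{proof}

\subsection{Damping of Fourier modes}

For labels $z,w$ in either half-plane, let $P_t^{zw}=G_t^z\circ(G_t^w)^\top$.

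\begin{lemma}\label{lem:damp}
Let $K=N^{\e_0}$ satisfy $r\le K^{-40}$. Suppose that $\|\Gc_t^z\|_{\max}\prec K^{-20}$ whenever $\im z_t\ge\eta'$, where $\eta'\ge1/N$. Let $\mu\le1/K$, and let $1-t$, $|z-E'|$ and $|w-E'|$ be at most $K^{-5}\mu$ for some bulk energy $E'$. If $\eta_t:=\min(|\im z_t|,|\im w_t|)\ge\eta'$, then
\[
\|(1-\Pi_\mu)P_t^{zw}\|+\|P_t^{zw}(1-\Pi_\mu)\|\prec(K\eta_t)^{-1}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: smallness persists.} Write $P=P^{zw}$ and $p_t^z=\im m(z)/\im z_t=-\partial_t\log|\im z_t|$. By the Schur test, $\|P\|\le(1+K^{-19})(p^zp^w)^{1/2}$ with high probability. By \eqref{flow}, $\dd P$ is the sum of $PSP\,\dd t$, a martingale, and a drift of norm $\prec K^{-20}\eta_t^{-2}$, again by the Schur test. For a vector $f$,
\[
(\partial_{uv}Pf)_x=-G^z_{xu}(G^zfG^w)_{vx}-(G^zfG^w)_{xu}G^w_{vx},\qquad \|G^zfG^w\|_{\HS}^2\prec\eta_t^{-3}\|f\|_2^2 .
\]
Therefore, simultaneously for all $f$, and likewise for $P^\top$,
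\begin{equation}\label{sq}
\sum s_{uv}\|\partial_{uv}Pf\|_2^2\prec K^{-40}\eta_t^{-3}\|f\|_2^2,\qquad \sum s_{uv}\|\partial_{uv}Pf\|_1^2\prec\eta_t^{-4}\|f\|_2^2 .
\end{equation}
By (G3) the martingale has norm $\prec K^{-20}/\eta_t$. Since $\exp\int_{t'}^t\|P\|\le C\eta_{t'}/\eta_t$, Gronwall's inequality gives, for a deterministic projection $\Pi$ and $t'\le t$,
\begin{equation}\label{persist}
\eta_t\|\Pi P_t\|\prec\eta_{t'}\|\Pi P_{t'}\|+K^{-20}.
\end{equation}
The same holds with $\Pi$ on the right.

\emph{Step 2: early times.} The matrix $\Theta_t=m(z)m(w)(1-tm(z)m(w)S)^{-1}$ solves $\dot\Theta=\Theta S\Theta$ with $\Theta_0=P_0$, and $\|\Theta\|\le\max(p^z,p^w)$. By Gronwall's inequality, $\|P-\Theta\|\prec K^{-10}$ while $\eta_t\ge K^{-3}$. If $z$ and $w$ lie in the same half-plane, then $\|\Theta\|\le C$, and \eqref{persist} proves the lemma.

\emph{Step 3: the case $w=\bar z$.} Put $\Pi_k=\Pi_{K^{-k}}$ and $\xi_q=\E\psi_q^*P\psi_q/(Np_t)$. By translation and reflection invariance, $\E P$ is a symmetric convolution with eigenvalues $p_t\xi_q$. Define $t_k$ by $\eta_{t_k}=K^{-3}(BK)^{1-k}$, where $B$ is a large constant. We claim that at time $t_k$,
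\begin{equation}\label{indk}
\eta_t\|(1-\Pi_k)P\|+\eta_t\|P(1-\Pi_k)\|\prec K^{-1},\qquad |\xi_q|\le\tfrac12\ \text{ if }\fd(q)\ge K^{-k-1}.
\end{equation}
For $k=1$ this follows from Step 2. By \eqref{persist}, the first bound extends to all later times. Once $\Pi_k$ has rank one it holds for all larger $k$, and we stop the induction.

Otherwise $(\Pi_k)_{00}\le CrK^{-2k}\le CrK^6\eta_t^2$ on $[t_k,t_{k+1}]$. Since $\|\Pi_kf\|_2^2\le(\Pi_k)_{00}\|f\|_1^2$, (G1) and \eqref{sq} give $\eta_t\|\Pi_k(P-\E P)\Pi_k\|\prec K^3r^{1/2}$. Hence $\eta_t\|P-\E P\|\prec1/K$ on this interval. Taking expectations in the equation for $P$ and using $\dot p=p^2$, we obtain
\begin{equation}\label{logistic}
\frac{\dd\xi_q}{\dd\log p}=\hat s(q)\xi_q^2-\xi_q+O(K^{-3/2}).
\end{equation}
On $[t_k,t_{k+1}]$, $\log p$ increases by $\log(BK)$. For $\fd(q)\ge K^{-k-1}$, \eqref{logistic} gives $|\xi_q|\le C/K$ at time $t_{k+1}$. This proves the first part of \eqref{indk} for $k+1$.

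If $K^{-k-2}\le\fd(q)<K^{-k-1}$, choose an integer $l\le CK^{1/2}$ with $\fd(lq)\ge K^{-k-1}$. The entries of $\E P$ are nonnegative and $1-\cos lu\le l^2(1-\cos u)$. So at time $t_k$,
\[
\xi_0-\xi_q\ge l^{-2}(\xi_0-\xi_{lq})\ge c/K,\qquad |\xi_q|\le\xi_0=1+O(K^{-19}).
\]
As $0\le\hat s(q)\le1$, the right side of \eqref{logistic} lies between $-\xi_q$ and $-\xi_q(1-\xi_q)$, up to $O(K^{-3/2})$. Comparison with these two equations gives $|\xi_q|\le1/2$ at time $t_{k+1}$ if $B$ is large. This completes the induction, which has $O(1/\e_0)$ steps.

\emph{Step 4: opposite half-planes.} Choose $k$ with $K^{-k}\le\mu<K^{1-k}$, so that $t_k\le t$. At time $t_k$, the Schur test gives $\|P^{zw}-P^{z\bar z}\|\prec|w-\bar z|\eta_{t_k}^{-2}\le(K\eta_{t_k})^{-1}$. Now apply \eqref{indk} and \eqref{persist}.
\end{proof}

\section{Proof of the main results}\label{sec:main}

\subsection{Proof of the local law}

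We prove \eqref{LL1} for $G=G_t^z$ with $\eta=\im z_t\ge N^{-1+\e}$. In this range $\Psi_\eta\le N^{-c_0}$ for some $c_0>0$. Let $M=N^{c_1}$ with $c_1$ small.

\emph{Step 1: a crude bound.} While $\|\Gc\|_{\max}\le1$, each entry of \eqref{flow} has drift at most $C\|\Gc\|_{\max}/\eta$ and quadratic variation $(PSP)_{xy}\le C\|SP\|_{\max}/\eta$. Suppose that $\|\Gc_{t'}\|_{\max}\prec\Lambda$ and that $\|SP\|_{\max}\prec\Lambda^2$ on $[t',t]$. Stopping and Gronwall's inequality give
\begin{equation}\label{crude}
\|\Gc_t\|_{\max}\prec(\im z_{t'}/\im z_t)^C\Lambda,
\end{equation}
provided the right side is at most $N^{-c}$. Taking $t'=0$ and $\|SP\|_{\max}\le Cr\eta^{-2}$, we get $\|\Gc\|_{\max}\prec\eta^{-C}r^{1/2}\le N^{-c_0/4}$ for $\eta\ge1/M$.

\emph{Step 2: if $\|\Gc\|_{\max}\prec N^{-c_0/4}$ for all $\eta\ge\eta'$, then \eqref{LL1} holds for $\eta\ge\eta'$.} Let $K=N^{\e_0}$ with $\e_0$ arbitrarily small. For $\eta\ge K^{-7}$, Step 1 gives \eqref{LL1} up to a factor $K^C$. The law of $H_t$ is invariant under translations and under conjugation by diagonal unitaries. So $\E G$ is scalar, and $\E\Gc\prec r$ by Lemma \ref{lem:exp}.

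Let $\eta\le K^{-7}$, and suppose that the sums of fourth powers are $\prec\vartheta$ for all labels $z+\ii y$, $y\ge0$. They are also $\prec K^{-40}/\eta$, by Ward's identity. Apply Lemma \ref{lem:damp} with $\mu=K^6\eta$, and then \eqref{derconc} with $\mathbf X=\Tr\Gc$. We get
\begin{equation}\label{G2}
\eta\|G^2-\E G^2\|_{\max}^2\prec\vartheta/K+K^C\vartheta_\eta,
\end{equation}
and likewise at the labels above $z$. The rows and columns of $G^2-\E G^2$ have squared $\ell^2$ norm $\prec\eta^{-3}$. So their $\ell^4$ norms are $\prec\eta^{-1}(\vartheta/K+K^C\vartheta_\eta)^{1/4}$. Integrate $\partial_zG=(1+(1-t)m')G^2$ vertically from height $K^{-7}$. This shows that $\vartheta$ can be replaced by $\vartheta/K+K^C\vartheta_\eta$. Starting from $\vartheta=N^C$ and iterating, we reach $\vartheta=K^C\vartheta_\eta$. Integrating \eqref{G2} then gives $\|G-\E G\|_{\max}\prec K^C\Psi_\eta$.

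\emph{Step 3: continuation.} Suppose that \eqref{LL1} holds for $\eta\ge\eta'$, and let $\eta'/M\le\eta\le\eta'$. By the spectral theorem, $|G|\le CM(1+\sum_j\im G_t^{z+\ii2^j\eta'})$, where $2^j\eta'\le1$. With $S_x=\diag(s_{xy})_y$, it follows that
\[
(SP)_{xy}\le\|S_x^{1/2}|G|S_x^{1/2}\|\,|G|_{yy}\prec M^2N^{-c_0}.
\]
By \eqref{crude}, the hypothesis of Step 2 holds down to $\eta'/M$. Finitely many repetitions prove \eqref{LL1}.

\emph{Step 4.} Let $t=1$ and $m_W=m+c_X$, with $X=\Gc_{00}$ and $D=10$. Lemma \ref{lem:conc} gives $\av G-m_W\prec\sigma_\eta$. Cauchy's formula gives $m_W'-m'\prec r$ and $\E\partial_z\Gc\prec r$. With \eqref{G2}, this bounds $\partial_z\Gc$. Finally, $-2(G\cS^+[\Gc]G)_{vu}=\partial_{uv}\sum s_{xy}\Gc_{xx}\Gc_{yy}$, so \eqref{G2} also holds for this matrix. Its expectation is the scalar $\E\av{G^2\cS^+[\Gc]}\prec\Psi_\eta(1+(\vartheta_\eta/\eta)^{1/2})$. For $\eta\ge K^{-7}$, both matrix bounds follow from Step 1 up to a factor $K^C$. This proves Theorem \ref{thm:LL}. \qed

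\subsection{Proof of the overlap estimates}

Let $K=N^{\e_0}$, and consider heights $\eta\gtrsim K^{C_0}/N$. The constant $C_0\ge50$ is chosen below, and then $\e_0$ is taken small. In this subsection, $X\lap Y$ means $X\prec K^CY$ with $C$ independent of $\e_0$ and $C_0$.

Put $G_t(\zeta)=(H_t-\zeta)^{-1}$ and $m_t(\zeta)=t^{-1/2}m(t^{-1/2}\zeta)$. Since $t^{-1/2}H_t$ has the law of $H$, all estimates for $H$ apply to $G_t(\zeta)$ when $t=1-o(1)$, also at random points $\zeta$.

Let $\tau\le K^{-9}$ and $t_0=1-\tau$, and let $\gamma$ be a function of $H_{t_0}$ with $|\gamma|\le K\Psi_\tau$. For $t\in[t_0,1]$ we now use the shifted paths
\[
w_t=w+(1-t)(m(w)+\gamma),\qquad G_t^w=G_t(w_t),\qquad \Gc_t^w=G_t^w-m_t(w_t),
\]
and their conjugates. Then $m_t(w_t)=m(w)+O(\tau|\gamma|)$ and
\[
\dd G^w=-G^w\dd H\,G^w+G^w\Delta^wG^w\dd t,\qquad \Delta^w=\cS^+[G^w]-m(w)-\gamma,\qquad \|\Delta^w\|\prec K^{-1}.
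\]
Integrating with the help of \eqref{LL2} and $\|PSP\|_{\max}\prec\vartheta_\eta$, we find
\begin{equation}\label{incr}
\|\Gc^w_t-\Gc^w_{t_0}\|_{\max}\lap(r\tau)^{1/2}+(N\im w_t)^{-1/2}.
\end{equation}

Fix $\eta\le\tau$ and bulk energies with $|E_1-E_2|\le2\tau$. Let $\eta_t=\eta+1-t$, $\Pi=\Pi_{K^8\tau}$, and
\[
\mathcal Z=\{E_j\pm\ii2^k\eta:\ j=1,2,\ \eta\le2^k\eta\le1\},\qquad \cW_t=1+\sum_{w\in\mathcal Z,\,\im w>0}\im G_t^w .
\]
By the spectral theorem, $\cW_t$ is comparable to $1+\sum_j|G_t^{E_j+\ii\eta}|$ up to a factor $C\log N$. Moreover $|G_t^w|\le C\cW_t$ for $w=E_j\pm\ii y$ with $y\ge\eta$. We also have $\|\cW_t\|\prec1/\eta_t$ and $(\cW_t)_{xx}\prec1$.

For an operator $T$ on $(\mathbb C^N)^{\otimes p}$, $p=1,2$, and a matrix $X$, define
\[
\widehat T=(\cW_t^{1/2})^{\otimes p}\,T\,(\cW_t^{1/2})^{\otimes p},\qquad \|T\|_t=N^{-p}\|\widehat T\|_{\HS},\qquad \|X\|_{t,*}=\|\cW_t^{-1/2}X\cW_t^{-1/2}\|_{\HS}.
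\]
For $p=2$, let $\Sigma$ exchange the two factors, and put $T^+[X]=N^{-1}\Tr_1((X\otimes1)T)$ and $T^-[X]=(T\Sigma)^+[X]$. Then
\begin{equation}\label{CS}
\begin{gathered}
|\av{XT}|\le\|X\|_{t,*}\|T\|_t,\qquad \|T\|_t\prec\|T\|(N\eta_t)^{-1/2}\qquad(p=1),\\
\|T^\pm[X]\|_t\le\|X\|_{t,*}\|T\|_t\qquad(p=2).
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:tr}
Let $\dd T_t=\dot T_t\dd t+\sum T_t^{xy}\dd h_{xy}$ on $[t_0,1]$, and put $\mathcal Q_t=\sum s_{xy}\|T_t^{xy}\|_t^2$. If $p=2$, assume that $T_t$ commutes with $\Sigma$ and that $\Pi$ has rank one. Let $\mathcal C_t$ be the maximum over $w,w'\in\mathcal Z$ of
\[
N^{-2}\|\Pi\diag(G^wT_tG^{w'})\|_2^2\quad(p=1),\qquad N^{-1}\max_\pm\|T_t^\pm[G^wG^{w'}]\|_t^2\quad(p=2).
\]
Suppose that, for a deterministic $\Lambda\ge N^{-C}$ and all $t$,
\[
\|T_{t_0}\|_{t_0}^2+\eta_t\mathcal C_t+\eta_t\mathcal Q_t+\eta_t^2\|\dot T_t\|_t^2\prec\Lambda^2+K^{-1}\|T_t\|_t^2.
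\]
Then $\|T_t\|_t\prec\Lambda$ on $[t_0,1]$.
\end{lemma}

\begin{proof}
Let $E_{xy}$ be the matrix units and $\nu=(K\eta_t)^{-1}$. For all matrices $Y$ and all vectors $f$ with $\Pi f=0$,
\begin{equation}\label{chan}
\Big\|\sum s_{xy}\widehat E_{xy}\otimes\widehat E_{yx}\Big\|\prec\nu,\qquad \sum s_{xy}|\Tr Y\widehat E_{xy}|^2\prec\nu\|Y\|_{\HS}^2,\qquad \|\widehat f\|_{\HS}^2\prec\nu\|f\|_2^2 .
\end{equation}
Indeed, the first operator is $(\sum_x\widehat E_{xx}\otimes\widehat S_x)\Sigma$, and the second sum is $\sum_x\Tr(Y^*\widehat S_xY\widehat E_{xx})$. Both bounds follow from $\sum_x\widehat E_{xx}=\cW$ and $\|\widehat S_x\|=\|S_x^{1/2}\cW S_x^{1/2}\|\prec\Psi_{\eta_t}$. For the third, $\|\widehat f\|_{\HS}^2=f^*(\cW\circ\cW^\top)f$, and we expand $\cW$. Terms containing the identity have norm $\prec1$. A term $G^w\circ(G^{w'})^\top$ has norm $\prec\nu$ by the Schur test if one height exceeds $K^2\eta_t$. The other terms are covered by Lemma \ref{lem:damp} at time $1$, applied to $t^{-1/2}H_t$.

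Apply It\^o's formula to $\Phi=\|T_t\|_t^2$. It contains one factor $\cW$ for each of the $p$ row and $p$ column indices of $T$. Put $B_w=G^w\cW^{-1}$, so that $\|B_w\|\le C$. Then $\cW^{-1/2}\dd\cW\,\cW^{-1/2}$ is a combination of $O(\log N)$ terms $B_w(-\widehat{\dd H}+\widehat{\Delta^w}\dd t)B_w$. The contributions are as follows.
\begin{itemize}
\item One factor $\dd\cW$ gives drift $\prec\nu\Phi$, and quadratic variation $\prec\nu\Phi^2$ by the second bound in \eqref{chan}.
\item The covariation of two row factors, or of two column factors, is $\prec\nu\Phi$ by the first bound.
\item For $p=1$, the covariation of the row and column factors is $\prec\max_{w,w'}N^{-2}\|\diag(G^wTG^{w'})\|_2^2$. Since $|\Tr(fG^wTG^{w'})|\le C\|\widehat f\|_{\HS}\|\widehat T\|_{\HS}$, the third bound shows that this is $\prec\mathcal C_t+\nu\Phi$. For $p=2$, fix the other two indices of $\widehat T$, apply the same estimate, and sum. The constant mode gives one of the partial traces $T^\pm$.
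\item The terms containing $\dd T$ give drift $\prec\Phi^{1/2}\|\dot T\|_t+\mathcal Q_t+(\Phi\mathcal Q_t/\eta_t)^{1/2}$ and quadratic variation $\prec\Phi\mathcal Q_t$. Here we used $\|\sum s_{xy}\widehat E_{yx}\widehat E_{xy}\|\prec1/\eta_t$.
\end{itemize}
Since $\int\dd t/\eta_t\le C\log N$, a bound $\sup_t\Phi\prec\Lambda_1^2$ implies $\sup_t\Phi\prec\Lambda^2+\Lambda\Lambda_1+K^{-1/2}\Lambda_1^2$. Iterating from $\Lambda_1=N^C$ proves the lemma.
\end{proof}

For $G=G(z)$ define
\[
A=\im G/\av{\im G},\qquad \fc^\pm=\av{A\cS^\pm[G]},\qquad F^\pm=\cS^\pm[G]-\fc^\pm .
\]
A subscript $t$ refers to $G_t$. We have $\av{AF^\pm}=0$, and $F^\pm$ is unchanged if $\cS^\pm[G]$ is replaced by $\cS^\pm[\Gc]$ in both places. Let $\|\cdot\|_{\rm row}$ be the largest absolute row or column sum. It dominates the operator norm, and $|\av{XT}|\le\|X\|_{\max}\|T\|_{\rm row}$. By Theorem \ref{thm:LL},
\begin{equation}\label{Fsize}
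\|A-1\|_{\max}+\|F^\pm\|_{\rm row}\prec\Psi_\eta,\qquad |\fc^+-m|+|\av{F^\pm}|\prec\Psi_\eta^2 .
\end{equation}
Suppose that $\Gc$ changes by $\epsilon_1$ in the maximum norm and $m$ by $\epsilon_2$. Then $\fc^+-m$, and $F^\pm$ in the row norm, change by $O_\prec(\epsilon_1+\Psi_\eta\epsilon_2)$. Hence their increments also satisfy \eqref{incr}. Let $\|\cdot\|_z$ denote the norm $\|\cdot\|_t$ with weight $1+|G(z)|$.

\begin{lemma}\label{lem:F1}
For $z\in\bD$ with $\eta=\im z\gtrsim K^{C_0}/N$, we have $\|F^\pm(z)\|_z\lap\sigma_\eta$.
\end{lemma}

\begin{proof}
For $\eta\ge K^{-10}$ use \eqref{CS} and \eqref{Fsize}. Otherwise take $\tau=K\eta$, $\gamma=0$, $E_1=E_2=\re z$, and the constant process $T=F^\pm_{t_0}(z_{t_0})$. We claim that $\eta_t\mathcal C_t\lap\sigma_\eta^2$.

Consider first the mode $q=0$, and put $\Gamma=1+(\vartheta_\eta/\eta)^{1/2}$. If $w$ and $w'$ lie in the same half-plane, then $\|G^wG^{w'}\|_{\max}\prec\Gamma$ by \eqref{LL2}. Otherwise we use the resolvent identity and $\av{T\im G^z_{t_0}}=0$, together with $\|G_t^w-G^z_{t_0}\|_{\max}\lap\Gamma\im w_t$ for $\im w>0$, which follows from \eqref{LL2} and \eqref{incr}. In both cases $\av{G^{w'}G^wT}\lap\Gamma\Psi_\eta\lap(\vartheta_\eta/\eta)^{1/2}$. The contribution to $\eta_t\mathcal C_t$ is $\eta_tN^{-1}|\av{G^{w'}G^wT}|^2\lap\sigma_\eta^2$.

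Now let $q\ne0$. Write $T$ as a combination of $T'=\cS^\pm[G^z_{t_0}]$ and $T'=1$, with coefficients $\prec1$. By translation invariance, $\Tr(\psi_qG^wT'G^{w'})$ has mean zero. Its derivatives in $H_{t_0}$ and $H_t-H_{t_0}$ are entries of products of three resolvents and bounded matrices, or entries of $G^z_{t_0}\cS^\pm[G^{w'}\psi_qG^w]G^z_{t_0}$. All of these are $\prec\eta^{-2}$, so the trace is $\prec N^{1/2}\eta^{-2}$ by (G1). There are $\lap Nr\eta^{d/2}$ such modes in $\Pi$. As $d\ge6$, their contribution to $\eta_t\mathcal C_t$ is
\begin{equation}\label{lowmodes}
\lap\eta N^{-2}\cdot Nr\eta^{d/2}\cdot\eta^{-4}=\sigma^2\eta^{d/2-3}\le\sigma^2 .
\end{equation}

Lemma \ref{lem:tr} now gives $\|T\|_t\prec\|T\|_{t_0}+K^C\sigma_\eta$. By \eqref{incr},
\begin{equation}\label{FT}
\|F^\pm(z)-T\|_{\rm row}\lap(\eta\vartheta_\eta)^{1/2},
\end{equation}
so $\|F^\pm(z)\|_z\prec\|T\|_{t_0}+K^C\sigma_\eta$ by \eqref{CS}. By scaling, $\|T\|_{t_0}$ is the quantity in the lemma at a height $\asymp K\eta$, up to logarithms. Induction over $O(1/\e_0)$ steps finishes the proof. The factors $K^C$ do not accumulate, because they enter additively.
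\end{proof}

We now specify $\gamma$. Given a deterministic $\zeta_0$ with $\im\zeta_0\asymp\tau$, take $\gamma=\fc^+_{t_0}(\zeta_0)-m_{t_0}(\zeta_0)$, and replace it by zero on the negligible event that it exceeds $K\Psi_\tau$. Let $w$ satisfy $\im w\ge\eta/4$, $|w_{t_0}-\zeta_0|\lap\tau$ and $|G_t^w|\le K^C\cW_t$. By \eqref{LL2} and \eqref{incr}, $\Delta_t^w-F_t^+(w_t)$ is a scalar bounded as in \eqref{incr}. If $\tau=K\eta$ or $\tau\le\eta_c$, then Lemma \ref{lem:F1} and \eqref{CS} give $\|G^w\Delta^wG^w\|_{t,*}\lap N\sigma_{\eta_t}$. Together with \eqref{chan}, this shows that
\begin{equation}\label{dG}
\av{T\dd G^w}\text{ has drift}\lap N\sigma_{\eta_t}\|T\|_t\text{ and quadratic variation}\lap\|T\|_t^2/\eta_t .
\end{equation}
The same holds for $\bar w$. For $p=2$ it holds for $T^\pm[\dd G^w]$, measured in $\|\cdot\|_t$.

\begin{lemma}\label{lem:F0}
In the setting of Lemma \ref{lem:F1}, let $w\in\bD$ satisfy $|w-z|\le K^3\eta$ and $\im w\ge\eta/2$. Then $|\av{G(w)^2F^\pm(z)}|+|\av{G(\bar w)^2F^\pm(z)}|\lap\vartheta_\eta$.
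\end{lemma}

\begin{proof}
By \eqref{LL2}, every matrix $Y$ satisfies
\begin{equation}\label{G2Y}
|\av{G(w)^2Y}|\prec|\av Y|+(\vartheta_\eta/\eta)^{1/2}\|Y\|_{\rm row}.
\end{equation}
With \eqref{Fsize}, this proves the claim for $\eta\ge K^{-10}$. Otherwise take $\tau$ and $T$ as in the last proof, and $\zeta_0=z_{t_0}$. Changing $\gamma$ alters $\cW_t$ only by a bounded factor, so still $\|T\|_t\lap\sigma_\eta$. By \eqref{dG},
\[
\av{(G_1^{w'}-G_{t_0}^{w'})T}\lap\sigma_\eta+N\eta\sigma_\eta^2\le2\eta\vartheta_\eta\qquad\text{for }|w'-w|\le\eta/4 .
\]
Cauchy's formula gives $|\av{G(w)^2T}|\prec|\av{G_{t_0}(w_{t_0})^2T}|+K^C\vartheta_\eta$. By \eqref{G2Y}, \eqref{FT} and \eqref{Fsize}, replacing $T$ by $F^\pm(z)$ on the left costs $K^C\vartheta_\eta$. The pair $(z_{t_0},w_{t_0})$ satisfies the hypothesis at a height $\asymp K\eta$, so induction applies as before. The proof for $\bar w$ is the same.
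\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:ov}]
Take $\tau=K^{-9}\eta_c$, $\eta=K^{C_0}/N$, $|E_j-E|\le\tau$ and $\zeta_0=E+\tau m(E)$. Then $m_{t_0}(\zeta_0)=m(E)$, the projection $\Pi$ has rank one, and
\[
\sigma_\tau+\tau\vartheta_\tau\lap\sigma,\qquad \Psi_\tau^2\lap r,\qquad N\sigma_{\eta_t}\asymp1/\eta_t .
\]
Let $G_*,A,F^\pm,\fc^\pm$ be taken at $(t_0,\zeta_0)$, and let $g_*=\av{G_*}$. Define
\[
\alpha=\av{A\cS^+[A]},\quad \beta=\av{A\cS^-[A]},\quad J^+=\cS^+[A]-\alpha,\quad J^-=\cS^-[A]-\beta .
\]
Then $|\alpha-1|+|\beta|\lap r$ by \eqref{Fsize}. Also $J^\pm=\im F^\pm/\im g_*$, so $\|J^\pm\|_{t_0}\lap\sigma$ by Lemma \ref{lem:F1}. Since $\partial_{xy}\alpha=2\av{J^+\partial_{xy}\im G_*}/\im g_*$, \eqref{chan} gives $|\nabla\alpha|^2\lap\sigma^2/\tau\lap\sigma$. Hence $\alpha-\E\alpha\lap\sigma^{1/2}$ by (G1).

Put $\mathcal K=N\sum s_{xy}E_{xx}\otimes E_{yy}$ and $\cT=\mathcal K-\alpha-\beta\Sigma$. Then
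\[
\cT^+[X]=\cS^+[X]-\alpha\av X-\beta X/N,\qquad \cT^-[X]=\cS^-[X]-\beta\av X-\alpha X/N .
\]
By the fourth moment bound in \eqref{LL1},
\begin{equation}\label{Knorm}
\|\mathcal K\|_t\le N^{-1}\|S(\cW\circ\cW^\top)\|_{\HS}\prec\sigma_{\eta_t}.
\end{equation}
The \emph{test labels} are $w=E_j\pm\ii y$ with $\eta\le y\le K^2\tau$. For them put $X_t^w=G_t^w-G_*$. Let $\mathcal O$ be the family consisting of $F^+$ and all processes $\cT^\pm[X^w_t]$. We claim that for all $t$, all test labels and all $T\in\mathcal O$,
\begin{equation}\label{levels}
\|\cT\|_t\prec\Lambda_2,\qquad \|T_t\|_t\prec\Lambda_1,\qquad \av{X_t^wT_t}\prec\Lambda_0,
\end{equation}
with $\Lambda_0,\Lambda_1,\Lambda_2\le K^C\sigma$.

\emph{Step 1: the time $t_0$.} By \eqref{Knorm} and $\|1\|_{t_0}+\|\Sigma\|_{t_0}\prec(N\tau)^{-1}$, we have $\|\cT\|_{t_0}\lap\sigma$. Write $X=X^w_{t_0}$ as $\av XA+X^\circ$. Since $G_*^*-G_*$ is a multiple of $A$, \eqref{LL2} and \eqref{Fsize} give $\|X^\circ\|_{\max}\lap(\tau\vartheta_\tau)^{1/2}\lap\sigma^{1/2}$. For the same reason, integrating Lemma \ref{lem:F0} gives $|\av{XF^\pm}|+|\av{XJ^\pm}|\lap\tau\vartheta_\tau\lap\sigma$. For two such matrices $X,X'$,
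\begin{align*}
\cT^\pm[X]&=\av XJ^\pm+\cS^\pm[X^\circ]+O(1)X/N,\\
\av{X'\cT^\pm[X]}&=\av X\av{X'J^\pm}+\av{X'}\av{XJ^\pm}+\av{X'^\circ\cS^\pm[X^\circ]}+O(1)\av{X'X}/N .
\end{align*}
Using \eqref{CS} for $\cS^\pm[X^\circ]$, we see that all quantities in \eqref{levels} are $\lap\sigma$ at time $t_0$.

\emph{Step 2: products of two resolvents.} Let $w,w'\in\mathcal Z$. We claim that
\begin{equation}\label{prod}
G^wG^{w'}=Y+c\,(X^{v}-X^{v'}),\qquad \|Y\|_{t,*}^2\prec\frac N{K\eta_t},\quad |c|\le\frac K{\eta_t},
\end{equation}
for some test labels $v,v'$. If one of $w,w'$ has height at least $K\eta_t$, take $c=0$. Otherwise both are test labels. If $|w_t-w'_t|\ge\eta_t/K$, use the resolvent identity with $Y=0$. In the remaining case, first move $w'$ away from the real axis by $4\eta_t/K$. This changes the product by a matrix $Y$ with $\|Y\|_{t,*}\prec K^{-1}(N/\eta_t)^{1/2}$.

\emph{Step 3: closing the estimates.} Suppose that \eqref{levels} holds for some deterministic $\Lambda_i$. By \eqref{prod} and \eqref{CS}, the process $\cT$ for $p=2$, and each $T\in\mathcal O$ for $p=1$, satisfy
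\[
\eta_t\mathcal C_t\prec K^{-1}\|T_t\|_t^2+K^{2-C_0}\Lambda_{p-1}^2 .
\]
The drift and quadratic variation of $\cT^\pm[X^w]$, and of $\av{X^wF^+}$, are bounded by \eqref{dG}. The form $\av{X'\cT^\pm[X]}$ is symmetric in $X$ and $X'$. Its differential therefore consists of two terms covered by \eqref{dG} with $T\in\mathcal O$, and the covariation
\[
N^{-3}\Tr\big[\cT\Sigma^{k}(G^w\otimes G^{w'})\mathcal K\Sigma(G^w\otimes G^{w'})\big],\qquad k\in\{0,1\}.
\]
This is at most $CN\|\cT\|_t\|\mathcal K\|_t\prec\Lambda_2/\eta_t$. By Lemma \ref{lem:tr} and Step 1, we may successively replace the $\Lambda_i$ by
\[
\Lambda_2'=K^C\sigma+K^{1-C_0/2}\Lambda_1,\qquad \Lambda_1'=K^C\Lambda_2'+K^{1-C_0/2}\Lambda_0,\qquad \Lambda_0'=K^C\Lambda_1'.
\]
As $C$ does not depend on $C_0$, a large $C_0$ gives $\max\Lambda_i'\le K^{3C}\sigma+K^{-1}\max\Lambda_i$. Iterating from $N^C$ proves the claim. From now on $C_0$ is fixed, and $C$ may depend on it.

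\emph{Step 4: eigenvectors.} The bounds hold simultaneously for all $E_1,E_2$. So we may take $t=1$, $E_1=\lambda_i$ and $E_2=\lambda_j$. The eigenvalue of $\cW_1$ on $u_l$ is at least $c/(|\lambda_l-\lambda_i|+\eta)$, and similarly with $j$. The two quantities in \eqref{ov1} are the matrix elements of $\cT$ between $u_i\otimes u_j$ and, respectively, $u_j\otimes u_i$ and $u_i\otimes u_j$. So they are $\lap\sigma$. More generally, with $y_l=N(\lambda_l-\lambda_i)$ and $n=N\eta$,
\begin{equation}\label{tail}
\sum_{l\ne i}\frac{|c_{il}-\alpha|^2}{n^2+y_l^2}\lap\sigma^2 .
\end{equation}
For $w=\lambda_i+\ii\eta$ we have $F^++\cT^+[X_1^w]=\cT^+[G(w)]-\fc^++\alpha g_*+\beta G_*/N$. Take the real part of the expectation in the vector $u_i$. By \eqref{levels},
\[
\sum_{l\ne i}(c_{il}-\alpha)\frac{y_l}{y_l^2+n^2}-\re(\fc^+-\alpha g_*)\lap\sigma .
\]
The kernel differs from $\mathbf 1_{|y_l|>1}/y_l$ by at most $Cn^2/(1+|y_l|^3)$. By \eqref{tail}, Cauchy--Schwarz and the local law, the sum in \eqref{ov2} equals $-2\re(\fc^+-\alpha g_*)$ up to an error $\lap\sigma$.

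It remains to identify this constant. Apply (G2) to $H_{t_0}$ with $y_{xa}=(G_*)_{ax}$. This gives $1+\zeta_0g_*+t_0\av{G_*\cS^+[G_*]}\lap\sigma$. The imaginary part of the left side is
\[
E\im g_*+\tau\im(m(E)g_*)+2t_0\im g_*\re\fc^+.
\]
Both $g_*$ and $\fc^+$ equal $m(E)$ up to $K^Cr$, and $\tau r\le\sigma$. Hence $E+2\re\fc^+\lap\sigma$. By \eqref{LL2} and scaling, $g_*-m_W(E)\lap\sigma$. By \eqref{ab}, the constant is therefore $E-\alpha(E-\fb)/\fa^2$ up to $K^C\sigma$. Replacing $E$ by $\lambda_i$ costs $K^Cr\tau$. Taking $\e_0$ small completes the proof.
\end{proof}

\subsection{Proof of the bulk universality}

From now on $K=(\eta_c/\omega)^{1/20}$, so that $N^{\e/20}\le K\le\sigma^{-1/20}$. We use the coordinate $x=N(\lambda-E)$. Let $\varrho$ be the semicircle law of $\fa V+\fb$ in this coordinate, with total mass $N$. Put $\mathsf v(x)=N(E+x/N-\fb)^2/(2\fa^2)$. For $R\asymp K^{-14}/\sigma$ let
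\[
\mathsf d(x)=\big||x|-R\big|,\qquad \chi(x)=\min\{1,(K\mathsf d(x)-1)_+\}.
\]
Consider a set $Y\subset(N^{-10}\mathbb Z\cap\operatorname{supp}\varrho)\setminus[-R,R]$ and an integer $k$. We call $Y$ \emph{admissible} if $|\#(Y\cap J)-\varrho(J)|\le2K$ for all intervals $J$ disjoint from $[-R,R]$. We call $k$ admissible if $|k-\varrho([-R,R])|\le K$. Define a probability density on $(-R,R)^k$ by
\[
\nu_{Y,k}(x)\propto\prod_{i<j}(x_i-x_j)^2\prod_i\Big[\chi(x_i)^2e^{-\mathsf v(x_i)}\prod_{y\in Y}(x_i-y)^2\Big].
\]

\begin{proposition}\label{prop:gibbs}
For some deterministic $R\asymp K^{-14}/\sigma$, the law of the configuration $\{N(\lambda_j-E)\}\cap(-R,R)$ is within total variation $C/K$ of a mixture of the laws $\nu_{Y,k}$ with admissible $Y,k$.
\end{proposition}

\begin{lemma}\label{lem:ope}
Let $Y,k$ be admissible and $1\le n\le R/8$. The configurations in $[-n,n]$ under $\nu_{Y,k}$ and for $\fa V+\fb$ are within total variation $CK^3n/R$.
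\end{lemma}

\begin{proof}[\bf Proof of Theorem \ref{thm:main}]
Combine the two statements with $n=N\omega=K^{-20}/\sigma$. The total error is at most $C/K+CK^{-3}$.
\end{proof}

\subsection{Proof of the optimality}

Let $\mathcal N(H)$ be the number of eigenvalues of $H$ in $[E-\omega,E+\omega]$. By GUE rigidity \cite{EYY}, $\mathcal N(aV+b)$ lies with high probability in a deterministic interval $B$ of length $N^{\e/4}$, uniformly in $a,b$. It suffices to show that $\mathbb P(\mathcal N(H)\in B)\to0$ uniformly in $B$.

For $1\le j\le N^{\e/4}$, put $\epsilon_j=jN^{-\e/2}\sigma$ and $H^j=E+(1+\epsilon_j)(H-E)$. Let $\widetilde H^j$ agree with $H^j$ for $|x-y|\le WN^{\e/(4d)}$, and with $H$ elsewhere. At most $CN^{\e/4}\sigma^{-2}$ variances change, each by a relative amount $O(\epsilon_j)$. The $N$ diagonal means change by $O(\epsilon_j)$, and $s_{xx}\ge cr$. So the relative entropy of $\widetilde H^j$ with respect to $H$ is at most $C\epsilon_j^2N^{\e/4}\sigma^{-2}\le CN^{-\e/4}$. By Pinsker's inequality,
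\[
\mathbb P(\mathcal N(H)\in B)\le\mathbb P(\mathcal N(\widetilde H^j)\in B)+CN^{-\e/8}.
\]
By \eqref{profile}, $\|\widetilde H^j-H^j\|\prec N^{-D}$. Moreover $\mathcal N(H^j)$ counts the eigenvalues of $H$ within $\omega/(1+\epsilon_j)$ of $E$. Consecutive radii differ by at least $cN^{-1+\e/2}$. By the local law, $\mathcal N(\widetilde H^j)-\mathcal N(\widetilde H^{j+1})\ge cN^{\e/2}$ with high probability. So at most one of these numbers lies in $B$. Averaging over $j$ proves Theorem \ref{thm:opt}. \qed

\section{Proof of Proposition \ref{prop:gibbs}}\label{sec:gibbs}

\subsection{Conditioning on the outer eigenvalues}

Put $R'=1/(4K\sigma)$ and $\Lambda=1/(K\eta_c)=4rR'$. Let $\theta$ be independent of everything else, with density $\mathsf p(\theta)=\Lambda^{-1}\cos^2(\pi\theta/(2\Lambda))$ on $[-\Lambda,\Lambda]$. The laws of $H$ and $H+\theta/N$ are within total variation $C\Lambda(Nr)^{-1/2}=C/K$. So we may work with the points $x_j=N(\lambda_j-E)+\theta$. The variable $\theta$ will absorb the term $\beta$ in \eqref{ov1}.

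Let $\mathsf g$ be the Stieltjes transform of $\sum_j\delta_{x_j}-\varrho$. By \eqref{LL2} and \eqref{ab}, with high probability,
\begin{equation}\label{rig}
|\mathsf g(z)|\le K^{1/2}/|\im z|\qquad\text{for all }|z|\le10R'\text{ and }|\theta|\le\Lambda.
\end{equation}
Heights not covered by \eqref{LL2} are included because $y\,|\av{G(u+\ii y)}|$ increases with $y$. Let $\Omega_0$ be the event that \eqref{rig} holds and that the conclusions of Theorem \ref{thm:ov} hold, with an exponent $\e'$ so small that $N^{\e'}\le\min(K,r^{-1/2})$. This event does not depend on $\theta$.

On $\Omega_0$, the Helffer--Sj\"ostrand formula gives $|\#\{x_j\in J\}-\varrho(J)|\le K$ for all intervals $J\subset[-2R',2R']$. Let $\mathsf w=\prod_j\chi(x_j)^2$. It equals one unless some $\mathsf d(x_j)\le2/K$. By averaging over $R\in[K^{-14}/\sigma,2K^{-14}/\sigma]$, we can fix $R$ with $\E(1-\mathsf w)\le C/K$. Call $x_j$ \emph{inner} if $|x_j|<R$, and \emph{outer} otherwise.

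Let $\mathsf f$ be a smooth cutoff, equal to one on $[-1,1]$ and supported in $[-2,2]$. Put
\[
U(x)=\sum_{j\text{ outer}}\frac{\mathsf f(x_j/R')}{x-x_j},\qquad U_Y(x)=\sum_{y\in Y}\frac{\mathsf f(y/R')}{x-y}.
\]
On $\Omega_0$, for admissible $Y$ and $|x|<R$,
\begin{equation}\label{far}
\sum_{j\text{ outer}}\frac1{x-x_j}-\sum_{y\in Y}\frac1{x-y}=(U-U_Y)(x)+O\Big(\frac K{R'}\Big),\qquad |(U-U_Y)'(x)|\le\frac{CK}{\mathsf d(x)^2}.
\end{equation}
The second bound is summation by parts. For the first, compare both sums of $(1-\mathsf f(\cdot/R'))/(x-\cdot)$ with the integral against $\varrho$. For $Y$ this is again summation by parts. For the $x_j$, let $\tilde{\mathsf f}$ be the usual almost analytic extension of $\mathsf f(\cdot/R')$. It equals one for $|z|\le R'$, and $|\bar\partial\tilde{\mathsf f}|\le C|\im z|/R'^2$. By the Cauchy--Pompeiu formula and \eqref{rig}, the difference is at most $\int|\bar\partial\tilde{\mathsf f}(z)\,\mathsf g(z)|\,|z-x|^{-1}\dd^2z\le CK/R'$.

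We cannot condition on the outer points exactly, because \eqref{stein} differentiates them too. Instead we condition on noisy values of $U$. Choose $O(K^4\log N)$ points $\mathsf x_l\in(-R,R)$ with $\mathsf d(\mathsf x_l)\ge1/K$, such that every $x\in(-R,R)$ with $\mathsf d(x)\ge1/K$ is within $K^{-4}\mathsf d(x)$ of one of them. With independent standard Gaussians $Z_l$, let
\[
o_l=\mathsf d(\mathsf x_l)U(\mathsf x_l)+K^{-4}Z_l,\qquad \Omega=\Omega_0\cap\{\max_l|Z_l|\le K\}.
\]
Let $Y=Y(o)$ minimize $\max_l|\mathsf d(\mathsf x_l)U_Y(\mathsf x_l)-o_l|$ over the finitely many admissible sets. On $\Omega\cap\{\mathsf w>0\}$ the minimum is at most $2K^{-3}$. Indeed, one competitor consists of the outer points in $[-2R',2R']$, moved by at most $N^{-8}$ to distinct lattice points, together with the rounded quantiles of $\varrho$ beyond. By \eqref{far}, on this event every inner point satisfies
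\begin{equation}\label{mismatch}
|(U-U_Y)(x_i)|\le CK^{-3}/\mathsf d(x_i).
\end{equation}

The measure $\mathbb Q=(\alpha/\E\alpha)\mathsf w\mathbf 1_\Omega\,\mathbb P$ is within $C/K$ of $\mathbb P$. Let $\mu_{o,k}$ be the symmetrized law of the inner points under $\mathbb Q$, given $o$ and their number $k$. By Pinsker's inequality, it suffices to prove that
\begin{equation}\label{goal}
\int\mathrm{Ent}(\mu_{o,k}\,|\,\nu_{Y(o),k})\,\dd\mathbb Q\le CK^{-2}.
\end{equation}
The eigenvalues have a joint density. Indeed, the coefficients of the characteristic polynomial are polynomials in the entries, with surjective differential at a diagonal matrix with distinct entries. So $\mu_{o,k}$ has a density.

\subsection{Integration by parts}

Fix $(o,k)$, and write $\mu=\mu_{o,k}$ and $\nu=\nu_{Y(o),k}$. Let $\mathsf l$ be the conditional density of $o$ given $(H,\theta)$, multiplied by the indicator that there are $k$ inner points. Let $\xi$ be the gradient of a smooth symmetric function on $\mathbb R^k$. Put $f_i=\mathsf w\mathsf l\xi_i$ for inner $i$, and $f_i=0$ otherwise.

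The matrix $\sum f_iu_iu_i^*$ is a bounded Lipschitz function of $H$. This is because the quotients $v_{ij}=(\xi_i-\xi_j)/(x_i-x_j)$ are bounded, and $\mathsf w$ vanishes when a point is near $\pm R$. So \eqref{stein} applies. With $\beta'=\beta\mathbf 1_{\Omega_0}$, integration by parts in $\theta$ gives $\E[\beta'(\partial_\theta+\mathsf p'/\mathsf p)\sum_if_i]=0$. Subtract this from \eqref{stein}, and write $\tilde a_{ij}=a_{ij}-\beta'$. We obtain $\E[\mathsf w\mathsf l\,\mathcal I(\xi)]=0$, where
\[
\mathcal I(\xi)=\sum_{i,j\text{ inner}}\tilde a_{ij}\partial_j\xi_i+\sum_{i\text{ inner}}\xi_i\Big[\sum_{j\ne i}\frac{2c_{ij}}{x_i-x_j}-\lambda_i+\sum_j\tilde a_{ij}\partial_j\log(\mathsf w\mathsf l)-\beta'\frac{\mathsf p'}{\mathsf p}(\theta)\Big].
\]
On $\Omega\cap\{\mathsf w\mathsf l>0\}$, Theorem \ref{thm:ov} and \eqref{far} give, with all indices inner,
\begin{equation}\label{Idec}
\frac{\mathcal I(\xi)}\alpha=\operatorname{div}\xi+\xi\cdot\nabla\log\nu+\sum_{i,j}\epsilon_{ij}\partial_j\xi_i+2\sum_{i<j}\epsilon'_{ij}v_{ij}+\sum_i(e_i+e_i')\xi_i .
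\end{equation}
Here $\epsilon_{ij}=\tilde a_{ij}/\alpha-\delta_{ij}$ and $\epsilon'_{ij}=(c_{ij}/\alpha-1)\mathbf 1_{|x_i-x_j|\le1}$ are $O(K\sigma)$, and $e_i=2(U-U_Y)(x_i)$. The term $e_i'$ collects the following.
\begin{itemize}
\item The errors in \eqref{ov2} and \eqref{far}, the shift $\theta/N$ in $\mathsf v'$, and the terms $(c_{ij}-\alpha)/(x_i-x_j)$ with $j$ outer and $|x_i-x_j|\le1$. Together they are $O(K^3\sigma)$.
\item The term $\beta\mathsf p'/(\alpha\mathsf p)$. Its $L^2$ norm is $O(Kr/\Lambda)=O(K^2\sigma)$.
\item The sum $\sum_j\epsilon_{ij}\partial_j\log\mathsf w$ over all $j$. It has $O(K)$ nonzero terms and is $O(K^3\sigma\mathsf w^{-1/2})$.
\item The sum $\sum_{j\text{ outer}}\epsilon_{ij}\partial_j\log\mathsf l$. It is $O(K^{13}\sigma)$, since $\mathsf d(\mathsf x_l)\sum_j|\partial_jU(\mathsf x_l)|\le CK^2$.
\end{itemize}
Consequently,
\begin{equation}\label{eprime}
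\int\max_i|e_i'|^2\,\dd\mathbb Q\le CK^{26}\sigma^2 .
\end{equation}

\subsection{The transport map}

By the theorems of Brenier and McCann \cite[Theorems 2.12 and 4.8]{Vi}, there is a convex function $\varphi$ on $\mathbb R^k$ such that $T=\nabla\varphi$ takes values in $[-R,R]^k$ and pushes $\mu$ to $\nu$. Moreover $\mu(x)=\nu(T(x))\det\nabla T(x)$ for $\mu$-almost every $x$, where $\nabla T$ is the Alexandrov Hessian. By uniqueness, we may average $\varphi$ over permutations and assume it symmetric. Take $\xi=T-x$. Convexity and symmetry give $\nabla\xi\ge-1$ and $v_{ij}\ge-1$.

The matrix $(a_{ij})$ is positive semidefinite, since $\sum t_it_ja_{ij}=N\sum s_{xy}|\sum_it_iu_i(x)\bar u_i(y)|^2$. On $\Omega_0$, the inner block of $\tilde a$ is close to the identity. So this block is always positive semidefinite. Also $c_{ij}\ge0$. Hence $\xi$ and its mollifications satisfy
\[
\mathcal I\ge-\mathcal B,\qquad \mathcal B=N^C\Big(1+|\mathsf p'/\mathsf p|+\sum_j|\partial_j\log(\mathsf w\mathsf l)|\Big),\qquad \sum_k\int\E[\mathsf w\mathsf l\mathcal B^2]\,\dd o\le N^{C'}.
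\]
The mollified Hessians converge almost everywhere to $\nabla T$. By Fatou's lemma, $\E[\mathsf w\mathsf l\,\mathcal I(\xi)]\le0$, and so
\begin{equation}\label{fatou}
\E[\mathsf w\mathsf l\mathbf 1_\Omega\,\mathcal I(\xi)]\le\E[\mathsf w\mathsf l\mathbf 1_{\Omega^c}\mathcal B].
\end{equation}
After summing over $k$ and integrating over $o$, the right side is $O(N^{-D})$.

Let $\phi(v)=v-\log(1+v)$ and $v_{iy}=\xi_i/(x_i-y)$. The function $2\log\chi-\mathsf v$ is concave on $(-R,R)$. The Jacobian equation therefore gives
\[
\log\frac\mu\nu\le\operatorname{div}\xi+\xi\cdot\nabla\log\nu-\Tr\phi(\nabla\xi)-2\sum_{i<j}\phi(v_{ij})-2\sum_{i,y}\phi(v_{iy}).
\]
We use the last three terms to absorb the errors in \eqref{Idec}, by means of the inequality $\phi(v)+\epsilon v\ge-\epsilon^2$ for $|\epsilon|\le1/2$.
\begin{itemize}
\item Since $k\le CR$, we have $\|\epsilon\|_{\HS}+\|\epsilon'\|_{\HS}\le CRK\sigma$. Diagonalizing $\nabla\xi$, we see that the terms with $\epsilon$ and $\epsilon'$ cost at most $C(RK\sigma)^2$.
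\item There are $n_i=\lceil\mathsf d(x_i)+K\rceil$ points $y\in Y$ within $Cn_i$ of $x_i$. Write $e_i\xi_i$ as the sum of $e_i(x_i-y)v_{iy}/n_i$ over these points. By \eqref{mismatch} the coefficients are $O(e_i)=O(K^{-2})$. Using one copy of $\sum\phi(v_{iy})$, the cost is $C\sum_in_iK^{-6}\mathsf d(x_i)^{-2}\le CK^{-2}$.
\item The points with $5R\le|y|\le6R$ give $\sum_y\phi(v_{iy})\ge c\xi_i^2/R$. Using the second copy, the terms with $e'$ cost at most $CR^2\max_i|e_i'|^2$.
\end{itemize}
Thus
\[
\log(\mu/\nu)\le\mathcal I(\xi)/\alpha+CK^{-2}+CR^2\max_i|e_i'|^2\qquad\text{on }\Omega .
\]
Multiply by $\alpha\mathsf w\mathsf l\mathbf 1_\Omega$, take expectations, and use \eqref{fatou}. Then sum over $k$ and integrate over $o$. By \eqref{eprime} and $R\asymp K^{-14}/\sigma$, this gives \eqref{goal}. \qed

\section{Proof of Lemma \ref{lem:ope}}\label{sec:ope}

We compare reproducing kernels by means of fast decreasing polynomials, in the spirit of \cite{Lu}. For a fixed number of points, universality of similar conditional measures is proved in \cite{KM}.

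Change variables so that $\fa V+\fb$ becomes $V$. Then $(-R,R)$ becomes a bulk interval $I=(E_0-\rho,E_0+\rho)$ with $\rho\asymp R/N$, and $[-n,n]$ becomes an interval $J$. Let $\mathcal H_j$ consist of the functions $p(x)e^{-Nx^2/4}$ with $\deg p<j$, and let $\mathsf K_j$ be the projection onto it in $L^2(\mathbb R)$. The eigenvalues of $V$ are determinantal with kernel $\mathsf K_N$. Put $N'=k+\#Y=N+O(K)$ and $\mathcal F=\{f\in\mathcal H_{N'}:f|_Y=0\}$. Then $\nu_{Y,k}$ is determinantal, and its kernel $\mathsf K_Y$ is the projection onto $\chi\mathcal F$ in $L^2(I)$.

\emph{Interpolation.} Around $k$ equally spaced quantiles of the semicircle law restricted to $I\cap\{\chi=1\}$, choose intervals of length $c/N$ at mutual distances at least $c/N$. Pick one node in each, and add the points of $Y$. The resulting $N'$ nodes lie in $[-2,2]$ and are $N^{-12}$-separated. Their counting function is within $CK$ of that of $N\varrho_{\rm sc}$. The function $\log\max(|x-\cdot|,N^{-12})$ has variation $O(\log N)$, so its sum over the nodes is
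\[
N\int\log|x-y|\,\varrho_{\rm sc}(\dd y)+O(K\log N).
\]
The integral is at most $x^2/4-1/2$, with equality on $[-2,2]$. Let $\ell_y\in\mathcal H_{N'}$ equal one at the node $y$ and vanish at the other nodes. It follows that
\begin{equation}\label{lagr}
\sup_{[-4,4]}|\ell_y|\le e^{CK\log N}.
\end{equation}

\emph{A polynomial cutoff.} Convolve the indicator of $[E_0-\rho/4,E_0+\rho/4]$ with a Gaussian of standard deviation $\rho/K$. The result is entire, and it is bounded for $|\im z|\le\rho/K$. By Bernstein's theorem, it is within $e^{-cK^2}$ on $[-4,4]$ of a polynomial $\mathsf q$ of degree $l\asymp K^3/\rho$. Note that $K\ll l\ll N$. Up to errors $e^{-cK^2}$, on $[-4,4]$ we have $|\mathsf q|\le1$, $\mathsf q=1$ on $J$, and $\mathsf q=0$ outside $I$.

\emph{Comparison of kernels.} Let $h$ be a unit vector supported in $J$.

First take $f\in\mathcal F$ with $\|\chi f\|_{L^2(I)}=1$. Choose the inner nodes so that $|f|^2\le CN$ at each of them. By \eqref{lagr}, $|f|\le e^{CK\log N}$ on $[-4,4]$. The function $\mathsf qf$ lies in $\mathcal H_{N+2l}$, whose elements have exponentially small relative mass outside $[-4,4]$. So $\|\mathsf qf\|_2\le1+N^{-D}$, and $|(h,\chi f)|\le\|\mathsf K_{N+2l}h\|_2+CN^{-D}$.

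Conversely, take a unit vector $g\in\mathcal H_{N-2l}$, so that $|g|\le N^C$. The function $f=\mathsf qg-\sum_{y\in Y}(\mathsf qg)(y)\ell_y$ lies in $\mathcal F$. By \eqref{lagr}, it is within $N^{-D}$ of $\mathsf qg$ on $I$. So $|(h,g)|\le\|\mathsf K_Yh\|_2+CN^{-D}$.

Taking suprema over $f$ and $g$, we obtain for the compressions to $L^2(J)$, with $\epsilon=N^{-10}$,
\[
\mathsf K_{N-2l}-\epsilon\mathsf P\le\mathsf K\le\mathsf K_{N+2l}+\epsilon\mathsf P,\qquad \mathsf K\in\{\mathsf K_Y,\mathsf K_N\}.
\]
Here $\mathsf P$ projects onto the span of the ranges, which has dimension $O(N)$. By the Plancherel--Rotach asymptotics \cite[Theorem 8.22.9]{Sz}, the orthonormal Hermite functions of degree $N+o(N)$ are bounded on $J$. Hence the compression of $\mathsf K_{N+2l}-\mathsf K_{N-2l}$ has trace at most $Cl|J|\le CK^3n/R$.

If $0\le\mathsf K'\le\mathsf K''\le1$ are trace class, their determinantal processes can be coupled so that the first is contained in the second \cite[Theorem 3.8]{Ly}. Their total variation distance is then at most $\Tr(\mathsf K''-\mathsf K')$. For both choices of $\mathsf K$, the operator $\mathsf K/(1+\epsilon)$ lies below $\mathsf K$ and below $(\mathsf K_{N+2l}+\epsilon\mathsf P)/(1+\epsilon)$. The traces of all these operators differ by at most $CK^3n/R+CN\epsilon$. The lemma follows. \qed

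\end{document}
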